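\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Leb}{Leb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Lebesgue components for cylinder flows and $\Z$-covers]{Lebesgue components in the spectrum of cylinder flows and of translation flows on $\Z$-covers}
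\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Almost every interval exchange transformation has singular spectrum. We prove that this fails for its infinite extensions. Over almost every interval exchange of genus at least two, almost every mean-zero step cocycle with sufficiently many jumps defines a skew product with a Lebesgue component of infinite multiplicity. The same holds for special flows under any given roof bounded away from zero, and for the vertical flow on typical recurrent $\Z$-covers with many branch points. For a cover with $k$ branch points, the component contains all Fourier modes of the deck group outside a set of measure $O(k^{-1/2})$. We also obtain $\pm1$-valued cocycles, with jumps accumulating at a single point, whose skew products are conservative and have pure countable Lebesgue spectrum.
\end{abstract}

\maketitle
\tableofcontents

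\section{Introduction}

\subsection{Motivation}
Interval exchange transformations (IETs) are the return maps of translation flows on compact surfaces. They move short intervals isometrically for long times, and this strongly restricts their spectrum. Katok proved that they are never mixing \cite{Ka}. Veech proved that almost all of them are rigid, and hence have singular spectrum \cite{Ve2}. The question whether an IET can have a Lebesgue component grew out of Veech's work; Berk \cite{Be} recently gave a negative answer for three intervals.

This paper concerns the same question in infinite measure. The return map of the flow on a $\Z$-cover of a translation surface is a \emph{cylinder flow}
\[
T_f(x,z)=(Tx,z+f(x)),
\]
where $T$ is an IET and $f$ is a step function. Suppose that $T$ is ergodic. If $\int f\neq0$, orbits drift to infinity and the spectrum is Lebesgue for a trivial reason. If $\int f=0$, the map is conservative \cite{At}. \emph{Can such a conservative system have a Lebesgue component?}

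Over a rotation it cannot, as we recall in Appendix~\ref{app}. We show that in every genus $g\ge2$ it can, and that it typically does once $f$ has enough jumps.

\subsection{Some previous results}
Work on these systems has concentrated on recurrence, ergodicity and ergodic integrals.
\begin{enumerate}
\item[(i)] For typical real step cocycles, ergodicity was proved by Chaika and Robertson over linearly recurrent IETs \cite{CR}, and by Argentieri, Berk and Trujillo over almost every IET \cite{ABT}. These are the closest results to ours, since they concern the same parameter space.
\item[(ii)] Other ergodic extensions were obtained through partial rigidity by Conze and Fr\k{a}czek \cite{CF} and by Berk and Lanneau \cite{BL}. Non-ergodic covers were found by Fr\k{a}czek and Ulcigrai \cite{FU}.
\end{enumerate}
Lebesgue spectrum is known for related systems in which nearby orbits shear. Examples are circle extensions of nonzero degree \cite{ILR} and certain area-preserving flows with a degenerate singularity \cite{FFK}. Helson and Parry \cite{HP} obtained it from random measurable cocycles. A step function produces no shear and has only finitely many parameters, so neither mechanism applies to it. We know of no earlier example of a Lebesgue component for a mean-zero step cocycle over an ergodic IET.

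\subsection{Setting}
Let $\pi$ be an irreducible permutation of $d$ symbols whose suspension surfaces have genus $g\ge2$. For $\lambda$ in the unit simplex of $\R^d$, let $T$ be the IET of $I=[0,1)$ with permutation $\pi$ and lengths $\lambda$. We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\Z$.

Let $G$ be $\Z$ or $\R$, with Haar measure and dual group $\widehat G$. Fix a measurable function $f_0\colon I\to G$, a vector of jumps $a\in(G\setminus\{0\})^k$, and $b\in\R$ such that
\[
P(a,b)=\{\beta\in(0,1)^k:\ a\cdot\beta=b\}
\]
is nonempty. Let $\PP$ be the normalized Lebesgue measure on $P(a,b)$, and let $\EE$ be its expectation. We consider the cocycles
\begin{equation}\label{eq:f}
f_\beta=f_0+\sum_{j=1}^k a_j\one_{[0,\beta_j)},\qquad \beta\in P(a,b).
\end{equation}
They have mean zero when $b=-\int f_0$. Birkhoff sums over $T$ are denoted by $S_n$.

A \emph{roof} is a measurable function $r\colon I\to\R$ with $r_0=\inf r>0$. It defines a special flow $\phi_t$ over $T_{f_\beta}$ on the space $\{(x,s,z): x\in I,\ 0\le s<r(x),\ z\in G\}$. For an open set $U\subset\widehat G$, let $H_U$ be the space of $L^2$ functions whose Fourier transform in $z$ vanishes almost everywhere outside $U$. We use this notation for both the map and the flow. In each case $H_U$ is invariant. \emph{Countable Lebesgue spectrum} means Lebesgue spectral type with infinite multiplicity almost everywhere.

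\subsection{Main results I: cylinder flows}

\begin{bigthm}[Lebesgue spectrum on an explicit set of modes (Section~\ref{sec:spectrum})]\label{A}
There is a constant $C_\pi\ge1$ such that the following holds for almost every $\lambda$. Let $f_0,a,b$ be as above, let $r$ be a roof, and suppose that
\[
\Theta=\Big\{\theta\in\widehat G:\ \sum_{j=1}^k\|\theta a_j\|^2>C_\pi\Big\}
\]
is nonempty. Then, for $\PP$-almost every $\beta$, both $T_{f_\beta}$ and the special flow over it have countable Lebesgue spectrum on $H_\Theta$.
\end{bigthm}

The sum defining $\Theta$ has mean value $k/12$ in $\theta$. Thus $\Theta$ is nonempty whenever $k>12C_\pi$, whatever the jumps are.

\begin{bigthm}[Typical step cocycles (Section~\ref{sec:applications})]\label{B}
Let $k>12C_\pi$. For almost every $\lambda$ and almost every real mean-zero step function $f$ with $k$ discontinuities, $T_f$ is conservative and ergodic, and has a countable Lebesgue component. In particular, $T_f$ is not rigid.
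\end{bigthm}

The ergodicity here is the theorem of \cite{ABT}. Our contribution is the spectral statement.

\subsection{Main results II: covers and pure Lebesgue spectrum}
Let $S$ be a compact translation surface with marked points $p_1,\dots,p_k$. A class in $H^1(S\setminus\{p_1,\dots,p_k\},\Z)$ defines a $\Z$-cover. We say that the cover is \emph{branched} at $p_j$ if the class takes a value $a_j\ne0$ on a small loop around $p_j$. The class can be carried along when the points move. The configurations for which the vertical flow has zero mean displacement in the deck group then form a locally affine hypersurface. We call them \emph{driftless}, and use the Lebesgue measure class on this hypersurface.

\begin{bigthm}[Translation flows on $\Z$-covers (Section~\ref{sec:applications})]\label{C}
For each stratum of genus $g\ge2$ there is a constant $C$ with the following property. For Masur--Veech almost every $S$, every $k>12C$, and almost every driftless $\Z$-cover of $S$ branched at $k$ points, the vertical flow is conservative and has countable Lebesgue spectrum on $H_\Theta$. Here $\Theta\subset\R/\Z$ is a nonempty open set whose complement has measure at most $5\sqrt{C/k}$.
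\end{bigthm}

The remaining modes are covered if the jumps may accumulate, however quickly. Let $J_2,J_3,\dots$ be disjoint open intervals in $(0,1/2)$ which decrease to $0$. Choose $\beta_j\in J_j$ uniformly and independently, and set
\[
\beta_1=\tfrac12+\beta_2-\beta_3+\beta_4-\cdots,\qquad A=\bigcup_{i\ge1}[\beta_{2i},\beta_{2i-1}).
\]
The set $A$ has measure $1/2$.

\begin{bigthm}[Pure Lebesgue spectrum (Section~\ref{sec:applications})]\label{D}
For almost every $\lambda$ and every sequence $(J_j)$ as above, the $\Z$-extension of $T$ by $f=2\one_A-1$ is almost surely conservative and has countable Lebesgue spectrum on all of $L^2(I\times\Z)$. In particular, all its $L^2$ correlations tend to zero.
\end{bigthm}

We make no claim about ergodicity in Theorems~\ref{C} and~\ref{D}.

\subsection{A road map to the proof of Theorem~\ref{A}}
We show that a large family of functions has square-integrable correlations. The following outline ignores small powers of the time $N$.
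\medskip

\underline{Step 1: a second moment.} Following the random-cocycle idea of \cite{HP}, we average the square of a correlation over $\beta$. This gives a sum over pairs of orbit segments. We decompose along the deck group and estimate each mode by renormalization; see \cite{ACRT} for this scheme in the study of self-similar flows on covers. Each pair then contributes a product of $k$ oscillatory integrals, one for each jump.
\medskip

\underline{Step 2: an isolated end forces cancellation.} A pair of segments has four ends. Suppose that, at some scale, one end is far from the other three. Two floors of a Rokhlin tower, one below that end and one above it, then carry patterns which differ by one point. This forces a definite loss in the oscillatory integrals. Losing a factor at each scale is a familiar device for twisted ergodic sums \cite{BS,Fo2}. Here the $k$ losses multiply, and so they beat any prescribed power of $N$.
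\medskip

\underline{Step 3: paired ends.} In the remaining terms the ends are close in pairs at most scales. A count shows that these terms have total weight about $1$ in each dyadic range of times. This just fails to be summable.
\medskip

\underline{Step 4: the second Lyapunov exponent.} The missing power comes from the genus. The paired terms are determined by a finite Rauzy path. By varying $\lambda$ inside the corresponding simplex, we show that nearly all of them have large discrepancy. This is a parameter exclusion in the spirit of \cite{AF}. A porosity argument then shows that their Birkhoff sums are unlikely to be bounded.

\subsection{Future directions}
For a cocycle with finitely many jumps, $\Theta$ always omits a neighbourhood of $0$. We do not determine the spectral type there, and in particular we do not prove that the whole spectrum is Lebesgue. A singular component may coexist with the Lebesgue one. Cocycles with few jumps and unbranched covers are also left open.

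\subsection{Organization of the paper}
Section~\ref{sec:towers} introduces the towers and counts the paired segments. Section~\ref{sec:twisted} proves the cancellation estimate, and Section~\ref{sec:conc} the non-concentration estimate. They are combined in Section~\ref{sec:spectrum} to prove Theorem~\ref{A}. The other theorems follow in Section~\ref{sec:applications}. Appendix~\ref{app} treats rotations.

\section{Renormalization and orbit segments}\label{sec:towers}

This section collects the properties of $T$ that we need. None of them involves the cocycle.

\subsection{Accelerated Rauzy--Veech induction}
As in \cite[Section~4]{AGY}, fix a loop at $\pi$ in the Rauzy diagram which has a positive matrix and cannot overlap itself. Stop the induction at the end of the $\ell$-th occurrence of this loop. This partitions $I$ into $d$ Rokhlin towers of \emph{level $\ell$}, whose \emph{floors} are half-open intervals. The floors of level $0$ are the exchanged intervals. The vectors of widths satisfy $\lambda^{(\ell-1)}=B_\ell\lambda^{(\ell)}$, where $B_\ell$ has positive integer entries.

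Write $|B|$ for the sum of the entries of $B$, and set $B_{\ell,\ell'}=B_{\ell+1}\cdots B_{\ell'}$. We have $B_\ell=B_1\circ\cR^{\ell-1}$, where $\cR\lambda$ is the normalization of $\lambda^{(1)}$. The map $\cR$ is conjugate to the first return of the induction to the cylinder of the loop. We use the following known facts.

\begin{theorem}[\cite{Ve1,Zo,AGY,Fo1}]\label{thm:RV}
The map $\cR$ preserves a mixing probability measure $\mu$ equivalent to Lebesgue measure, and $\log|B_1|\in L^1(\mu)$. Since $g\ge2$, the two largest Lyapunov exponents satisfy $\chi_1>\chi_2>0$.
\end{theorem}

From now on $\lambda$ is generic for the theorems of Oseledets and Birkhoff. We apply the latter to countably many functions and to all powers of $\cR$. We also assume that $T$ is ergodic \cite{Ma,Ve1} and has no periodic points.

A tower of level $\ell'>\ell$ is a stack of \emph{$\ell$-passages}, each of which runs once through a tower of level $\ell$. The entries of $B_{\ell,\ell'}$ count these passages, and they are at least $2^{\ell'-\ell-1}$. The \emph{$(\ell,\ell')$-digit} of a point consists of its tower of level $\ell'$ and the position of its $\ell$-passage in that stack. It takes $|B_{\ell,\ell'}|$ values. Together with the floor of level $\ell$, it determines the floor of level $\ell'$.

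Let $w_\ell$ and $W_\ell$ be the least and greatest widths at level $\ell$, and let $q_\ell$ be the least height. Positivity gives
\begin{equation}\label{eq:widths}
W_{\ell+1}\le w_\ell,\qquad W_\ell\le|B_{\ell,\ell'+1}|\,w_{\ell'}\quad(\ell\le\ell'),
\end{equation}
as well as $|B_{0,\ell-1}|\le q_\ell\le W_\ell^{-1}\le|B_{0,\ell}|$. Consequently
\begin{equation}\label{eq:growth}
q_\ell,\ w_\ell^{-1},\ W_\ell^{-1}=e^{\chi_1\ell+o(\ell)}.
\end{equation}

Let $\Delta_\ell$ be the set of length vectors which have the same Rauzy path as $\lambda$ up to level $\ell$. It is the simplex spanned by the normalized columns of $B_{0,\ell}$. Thus $B_{0,\ell}$ is within $O(|B_{0,\ell}|\diam\Delta_\ell)$ of a matrix of rank one. Its second singular value is $e^{\chi_2\ell+o(\ell)}$, so
\begin{equation}\label{eq:diam}
\diam\Delta_\ell\ge e^{(\chi_2-\chi_1)\ell+o(\ell)}.
\end{equation}

\subsection{Segments and their types}
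A \emph{segment} is a pair $\sigma=(x,n)$ with $x\in I$ and $n\ge1$. Its \emph{ends} are $x$ and $T^nx$. Put
\[
\nu_\sigma=\sum_{i=0}^{n-1}\delta_{T^ix},\qquad N_\sigma(t)=\nu_\sigma[0,t).
\]
With this notation,
\begin{equation}\label{eq:sum}
S_nf_\beta(x)=S_nf_0(x)+\sum_{j=1}^k a_jN_\sigma(\beta_j).
\end{equation}
For every Borel set $J$ we have
\begin{equation}\label{eq:transport}
\nu_\sigma(TJ)=\nu_\sigma(J)+\one_{TJ}(x)-\one_{TJ}(T^nx).
\end{equation}
Let $\gamma(\sigma)\in\Z^d$ count the visits of $\sigma$ to the exchanged intervals. The \emph{deviation} of $\sigma$ is $\dev\sigma=|\gamma(\sigma)-n\lambda|_\infty$.

If $n\le q_\ell$, the segment passes the top of a tower of level $\ell$ at most once. Its \emph{type} at level $\ell$ records the floors of its two ends and whether it passes a top. We label floors by tower and height. We admit all such triples as types, requiring only that the second floor lie above the first in the same tower when no top is passed. A type $\tau$ determines a length $n(\tau)$ and a visit vector $\gamma(\tau)$. These data are the same for all length vectors in $\Delta_\ell$.

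\subsection{Blocks and paired segments}
Let $s\ge2$ and $L\ge2s+1$ be integers. \emph{Block $i$}, for $i\ge0$, consists of the levels from $\ell=iL$ to $\ell+L$. Its intermediate level is $\ell'=\ell+L-s$. Let also $\Lambda\ge1$ and $0<\varepsilon<1/6$.

\begin{definition}
With this notation:
\begin{enumerate}
\item[(i)] The block is \emph{bounded} if $|B_{\ell,\ell+L+1}|\le\Lambda$.
\item[(ii)] A point is \emph{regular} in the block if two conditions hold. Its $(\ell+1)$-passage is neither first nor last in its tower of level $\ell'$. Its floor of level $\ell+L$ is neither leftmost nor rightmost in its floor of level $\ell'$.
\item[(iii)] Two points are \emph{linked} in the block if they lie in the same tower of level $\ell'$, in equal or consecutive $(\ell+1)$-passages.
\item[(iv)] Four labelled points are \emph{paired} in the block if each is linked to at least one of the other three.
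\end{enumerate}
\end{definition}

Let $\Omega_M$ be the set of points which, for every $m\ge M$, are regular in all but at most $\varepsilon m$ of the first $m$ blocks. Let $\cE_m$ be the set of pairs of types at level $mL$ whose four ends are paired in at least $(1-6\varepsilon)m$ of the first $m$ blocks. The set $\cE_m$ depends only on $\Delta_{mL}$.

\begin{lemma}\label{lem:count}
Given $\delta>0$, one can choose $\varepsilon,s,L,\Lambda$, independently of $\lambda$, so that for almost every $\lambda$:
\begin{enumerate}
\item[(i)] for large $m$, at most $\varepsilon m$ of the first $m$ blocks are not bounded;
\item[(ii)] $\Leb(\Omega_M)\to1$ as $M\to\infty$;
\item[(iii)] for large $m$, $\#\cE_m\le e^{(2\chi_1+\delta)mL}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\mathcal J\subset\{1,\dots,N\}$ and $A>0$ we have
\[
\sum_{j\in\mathcal J}\log|B_j|\le A\,\#\mathcal J+\sum_{j\le N}(\log|B_j|-A)_+.
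\]
Take $A$ large and then $\varepsilon$ small. By Birkhoff's theorem, for large $N$,
\begin{equation}\label{eq:UI}
\sum_{j\in\mathcal J}\log|B_j|\le\delta N/8\qquad\text{whenever }\#\mathcal J\le6\varepsilon N.
\end{equation}
Next choose $s$ with $2^{3-s}<\varepsilon$. Then choose $L\ge2s+1$ so large that
\begin{equation}\label{eq:L}
\begin{gathered}
\int\log|B_{0,L-s-1}|\,d\mu\le(\chi_1+\delta/8)L,\\
\log1000+4(s+1)\int\log|B_1|\,d\mu\le\delta L/4.
\end{gathered}
\end{equation}
Finally choose $\Lambda$ with $\mu(|B_{0,L+1}|>\Lambda)<\varepsilon$. This gives (i).

For (ii), consider one block. A floor of level $\ell+1$ contains at least $2^{s-1}$ floors of each tower of level $\ell'$. At most two of these lie in the first or last passage of that tower. Likewise, a floor of level $\ell'$ contains at least $2^{s-1}$ floors of each tower of level $\ell+L$. Its two extreme subfloors therefore fill a proportion at most $2^{2-s}$ of it. Hence, given the floor of level $\ell$, a point is irregular with probability at most $2^{3-s}<\varepsilon$. Irregularity is determined by the floor of level $\ell+L$. The strong law for bounded martingale differences gives (ii).

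For (iii), set $Y_i=|B_{\ell+1,\ell'}|$ and $V_i=|B_{\ell+1}|\,|B_{\ell',\ell+L}|$ in block $i$. A floor of level $mL$ is determined by its floor of level $0$ and by three digits in each block. The $(\ell+1,\ell')$-digit takes $Y_i$ values, and the other two together take at most $V_i$ values.

If four points are paired, their graph of links contains one of the $3$ perfect matchings or one of the $16$ spanning trees. So their $(\ell+1,\ell')$-digits can be chosen in at most
\[
3\cdot3^2Y_i^2+16\cdot3^3Y_i\le500Y_i^2
\]
ways. In the other blocks we use the bound $Y_i^4$. There are at most $2^m$ choices for the set of these other blocks, and by \eqref{eq:UI} the product of $Y_i^2$ over them is at most $e^{\delta mL/4}$. Therefore
\[
\#\cE_m\le4d^4\,1000^m\,e^{\delta mL/4}\prod_{i<m}V_i^4Y_i^2.
\]
By Birkhoff's theorem and \eqref{eq:L}, this is at most $e^{(2\chi_1+3\delta/4)mL+o(m)}$.
\end{proof}

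\subsection{Paired segments with small deviation}
Let $\cS_m$ be the set of $(\tau,\tau')\in\cE_m$ such that
\[
n(\tau)>q_{(m-1)L}\qquad\text{and}\qquad|\gamma(\tau)-n(\tau)\lambda|_\infty<e^{\chi_2mL/2}.
\]

\begin{lemma}\label{lem:exclusion}
For almost every $\lambda$, we have $\#\cS_m\le e^{-\chi_2mL/2+o(m)}\,\#\cE_m$.
\end{lemma}

\begin{proof}
Put $\ell=mL$ and fix one simplex $\Delta_\ell$. The set $\cE_m$ and the number $q_{\ell-L}$ are constant on it. A given pair belongs to $\cS_m$ only if $\lambda$ lies in a fixed ball of radius $\rho=\sqrt d\,e^{\chi_2\ell/2}/q_{\ell-L}$.

Such a ball fills a proportion at most $2d\rho/\diam\Delta_\ell$ of the simplex. Indeed, let $A$ be the largest area of a section of $\Delta_\ell$ orthogonal to a fixed diameter. The ball meets $\Delta_\ell$ in volume at most $2\rho A$. By convexity, the volume of $\Delta_\ell$ is at least $A\diam\Delta_\ell/(d-1)$.

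Apply Markov's inequality on each simplex. The bound
\[
\#\cS_m\le m^2\,\frac{2d\rho}{\diam\Delta_\ell}\,\#\cE_m
\]
fails on a set of $\lambda$ of normalized measure at most $m^{-2}$. By Borel--Cantelli, it holds almost surely for large $m$. Now use \eqref{eq:growth} and \eqref{eq:diam}.
\end{proof}

\section{Twisted integrals of counting functions}\label{sec:twisted}

We now estimate the contribution of one jump. Fix segments $\sigma$ and $\sigma'$. One of their four ends is \emph{isolated} in a block if it is regular there and is linked to none of the other three ends. For $\alpha,\alpha',\eta\in\R$, put
\[
u(t)=e\big(\alpha N_\sigma(t)-\alpha'N_{\sigma'}(t)+\eta t\big),\qquad
\Psi(\alpha,\alpha',\eta)=\int_0^1u(t)\,dt.
\]

\begin{lemma}\label{lem:angle}
Let $A,A'\in\mathbb C$ satisfy $|A|\le p$ and $|A'|\le p'$. Then, for $\xi\in\R$,
\[
|A+A'|+|A+e(\xi)A'|\le2(p+p')-\min(p,p')\|\xi\|^2.
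\]
\end{lemma}

\begin{proof}
By convexity we may assume that $|A|=p>0$ and $|A'|=p'>0$. In one of the two sums, the angle $\vartheta\in[0,\pi]$ between the summands is at least $\pi\|\xi\|$. The modulus of that sum falls short of $p+p'$ by at least
\[
\frac{pp'(1-\cos\vartheta)}{p+p'}\ge\min(p,p')\|\xi\|^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:twist}
Suppose that there are $m_1+m_2$ distinct bounded blocks such that an end of $\sigma$ is isolated in $m_1$ of them and an end of $\sigma'$ is isolated in the other $m_2$. Then, for every $\eta$,
\[
|\Psi(\alpha,\alpha',\eta)|\le\exp\Big(-\frac{m_1\|\alpha\|^2+m_2\|\alpha'\|^2}{\Lambda}\Big).
\]
\end{proposition}

\begin{proof}
Let $\mathcal M_\ell$ be the maximum of $|F|^{-1}|\int_Fu|$ over the floors $F$ of level $\ell$. Then $|\Psi|\le\mathcal M_0$ and $\mathcal M_\ell\le\mathcal M_{\ell+1}\le1$. Consider a bounded block, starting at level $\ell$, in which an end $y$ of $\sigma$ is isolated. By symmetry it suffices to prove that
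\begin{equation}\label{eq:contract}
\mathcal M_\ell\le(1-\|\alpha\|^2/\Lambda)\,\mathcal M_{\ell+L}.
\end{equation}

Fix a floor $F$ of level $\ell$. In the tower of level $\ell'$ containing $y$, take the $(\ell+1)$-passages immediately before and after the passage of $y$. They exist because $y$ is regular. Since $B_{\ell+1}$ is positive, each has a floor contained in $F$. Call these floors $E^-$ and $E^+$. A power of $T$ carries $E^-$ up the tower onto $E^+$, and acts on it as a translation $t\mapsto t+v$. The only end met on the way is $y$, because $y$ is isolated.

Let $y^-\in E^-$ be the point below $y$. Iterating \eqref{eq:transport} for the initial subintervals of $E^-$, we find a constant $\zeta$ of modulus one such that, for $t\in E^-$,
\[
u(t+v)=\begin{cases}\zeta\,u(t),&t\le y^-,\\ \zeta\,e(\pm\alpha)\,u(t),&t>y^-.\end{cases}
\]
Let $F_1$ and $F_2$ be the leftmost and rightmost floors of level $\ell+L$ in $E^-$. Put $A=\int_{F_1}u$ and $A'=\int_{F_2}u$. By regularity, $y^-$ lies between $F_1$ and $F_2$. So the integral of $u$ over $F_1\cup F_2$ is $A+A'$, and its integral over the translate of this set in $E^+$ is $\zeta(A+e(\pm\alpha)A')$.

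Apply Lemma~\ref{lem:angle} to these four floors, with $p=\mathcal M_{\ell+L}|F_1|$ and $p'=\mathcal M_{\ell+L}|F_2|$. On the other floors of level $\ell+L$ in $F$, use the definition of $\mathcal M_{\ell+L}$. This gives
\[
\Big|\int_Fu\Big|\le\mathcal M_{\ell+L}\big(|F|-w_{\ell+L}\|\alpha\|^2\big).
\]
Since $|F|\le\Lambda w_{\ell+L}$ by \eqref{eq:widths}, we obtain \eqref{eq:contract}.
\end{proof}

\section{Non-concentration of Birkhoff sums}\label{sec:conc}

The aim of this section is to show that a segment with large deviation is unlikely to have a prescribed Birkhoff sum. Blocks play no role here, so the exponent we obtain does not depend on the choices in Lemma~\ref{lem:count}.

\begin{proposition}\label{prop:conc}
There is $c_1>0$, depending only on $\pi$ and the fixed loop, with the following property. For almost every $\lambda$ and all $f_0,a,b$ with $k\ge3$, there is a constant $C$ such that
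\[
\sup_{z\in\R}\PP\big(|S_nf_\beta(x)-z|\le1\big)\le Ce^{-c_1\ell}
\]
for all $\ell$ and all segments $\sigma=(x,n)$ satisfying
\begin{equation}\label{eq:large}
n\le q_\ell,\qquad\dev\sigma\ge e^{\chi_2\ell/2}.
\end{equation}
\end{proposition}

\subsection{Second differences of the discrepancy}
Extend $\nu_\sigma$, the floors, and the function $D(t)=N_\sigma(t)-nt$ from $[0,1)$ to $\R$ with period one. Then $D(t+u)-D(t)=\nu_\sigma[t,t+u)-nu$ for $u\ge0$. Define
\[
Q(t,u,v)=D(t+u+v)-D(t+u)-D(t+v)+D(t).
\]

\begin{lemma}\label{lem:porous}
There is $c_0>0$, depending only on $\pi$ and the fixed loop, such that the following holds for almost every $\lambda$ and every $R>0$. If $\ell$ is large, then every $\sigma$ satisfying \eqref{eq:large} has
\[
\Leb\{(t,u,v)\in[0,1]^3:\ |Q(t,u,v)|\le R\}\le e^{-c_0\ell}.
\]
\end{lemma}

\begin{proof}
Let $\omega(\rho)$ be the maximum of $|\nu_\sigma(J)-\nu_\sigma(J')|$ over half-open intervals with $|J|=|J'|\le\rho$. It is nondecreasing, and $\omega(2\rho)\le2\omega(\rho)$. We need three further properties.
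\begin{itemize}
\item We have $\omega(w_\ell)\le2$. Indeed, $\sigma$ visits each floor of level $\ell$ at most once.
\item We have $\omega(1)\ge\dev\sigma$. Indeed, the average of $\nu_\sigma$ over the translates of an interval $J$ is $n|J|$.
\item The oscillation of $Q$ on a closed cube of side $\rho$ is at most $4\omega(\rho)$. Indeed, a change in $u$ or in $v$ costs at most $\omega(\rho)$, and a change in $t$ costs at most $2\omega(\rho)$.
\end{itemize}
Put $\varphi(i)=\log_2\max\{\omega(2^{-i}),R+2\}$. Let $p$ be a large integer. Call an integer $i\ge p$ \emph{useful} if
\begin{enumerate}
\item[(a)] $\varphi(i)-\varphi(i+p)\ge7$, and
\item[(b)] for some $j\ge1$ we have $2^{-i}\le w_j$ and $2^{p-i}\ge2W_{j-1}$.
\end{enumerate}

\emph{There are many useful integers.} The function $\varphi$ is nonincreasing and $1$-Lipschitz. By \eqref{eq:growth} and the first two properties, for large $\ell$ it is constant for $i\ge\lfloor2\chi_1\ell\rfloor$, and its total decrease is at least $\frac23\chi_2\ell$. Hence
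\[
\sum_{i\ge0}\big(\varphi(i)-\varphi(i+p)\big)\ge p\big(\tfrac23\chi_2\ell-p\big).
\]
Each term is at most $p$, and at most $2\chi_1\ell$ terms are nonzero. So (a) holds for at least $\frac23\chi_2\ell-p-14\chi_1\ell/p$ integers. All of them satisfy $2^{-i}>w_\ell$.

Apart from boundedly many, each such $i$ satisfies $w_{j+1}<2^{-i}\le w_j$ for some $1\le j<\ell$. By \eqref{eq:widths}, condition (b) holds if $|B_{j-1,j+2}|\le2^{p-1}$. Also by \eqref{eq:widths}, each $j$ accounts for at most $1+\log_2|B_{j-1,j+2}|$ values of $i$. By Birkhoff's theorem, the number of these integers which fail (b) is at most
\[
\ell\int_{\{|B_{0,3}|>2^{p-1}\}}\big(1+\log_2|B_{0,3}|\big)\,d\mu+o(\ell).
\]
Fix $p$ so that both this integral and $14\chi_1/p$ are at most $\chi_2/6$. For large $\ell$ there are then at least $\chi_2\ell/4$ useful integers.

\emph{Each useful integer creates holes.} Let $i$ be useful and write $h=\omega(2^{-i})$. We claim that every interval $J$ of length $2^{p-i}$ contains two intervals of equal length whose $\nu_\sigma$-masses differ by at least $h/3-2$.

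To see this, take two intervals realizing $h$, and let $j$ be as in (b). Each of them meets at most two floors of level $j$. Cut them into at most three pairs of intervals of equal length, with each interval inside one floor. For one pair the masses differ by at least $h/3$. The interval $J$ contains a floor of level $j-1$, and therefore a floor of every tower of level $j$. Slide the two intervals along their towers into $J$. By \eqref{eq:transport}, each mass changes by at most one. This proves the claim.

Now take a closed cube of side $2^{p-i}$ with lowest corner $(t_0,u_0,v_0)$. Apply the claim to the interval starting at $t_0+u_0+v_0$. Write the two resulting intervals as $[y,y+u')$ and $[y+v',y+v'+u')$, with $v'\ge0$, and put $t=y-u_0-v_0$. The four points
\[
(t,u_0,v_0),\quad(t,u_0+u',v_0),\quad(t,u_0,v_0+v'),\quad(t,u_0+u',v_0+v')
\]
lie in the cube. The sum of the values of $Q$ at these points, with signs $+,-,-,+$, equals $Q(y,u',v')$. This is the difference of the two masses. So $|Q|\ge h/12-1/2$ at one of the points.

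Divide the cube into $2^{6p}$ cubes of side $2^{-i-p}$. By (a), we have $\omega(2^{-i-p})\le h/128$ and $h\ge128(R+2)$. On a small cube containing the point just found,
\[
|Q|\ge\frac h{12}-\frac12-\frac{4h}{128}>R.
\]

\emph{Conclusion.} Select at least $\chi_2\ell/(8p)$ useful integers which are at least $2p$ apart. At each of them in turn, a proportion $2^{-6p}$ is removed from every remaining dyadic cube. The set $\{|Q|\le R\}$ therefore has measure at most $(1-2^{-6p})^{\chi_2\ell/(8p)}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:conc}}
Use all coordinates except $\beta_3$ to parametrize $P(a,b)$, and fix $\beta_4,\dots,\beta_k$. Put $s_1=-a_1\beta_1/a_3$ and $s_2=-a_2\beta_2/a_3$, so that $\beta_3=s_0+s_1+s_2$ for a constant $s_0$. By \eqref{eq:sum}, there are functions $g_1,g_2$ with
\[
S_nf_\beta(x)=g_1(s_1)+g_2(s_2)+a_3D(s_0+s_1+s_2).
\]
Let $E$ be the set of $(s_1,s_2)$ for which $\beta\in P(a,b)$ and this sum is within $1$ of $z$. It lies in a rectangle depending only on $a$. By two applications of Cauchy--Schwarz, $\Leb(E)^4$ is at most a constant times the measure of the set of $(s_1,s_1',s_2,s_2')$ with $\{s_1,s_1'\}\times\{s_2,s_2'\}\subset E$.

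For such a quadruple, taking the alternating sum removes $g_1$ and $g_2$. This leaves
\[
|Q(s_0+s_1+s_2,\ s_1'-s_1,\ s_2'-s_2)|\le4/|a_3|.
\]
Since $Q$ is periodic in each variable, Lemma~\ref{lem:porous} gives $\Leb(E)^4\le Ce^{-c_0\ell}$. The constant is uniform in $z$ and in the fixed coordinates. Integrating over those coordinates proves the proposition with $c_1=c_0/4$.\qed

\section{The spectrum}\label{sec:spectrum}

We can now fix the constants. Apply Lemma~\ref{lem:count} with $\delta=\min(c_1/2,\chi_2/4)$, and set
\[
C_\pi=1+3\chi_1L\Lambda/\varepsilon.
\]
Take $\lambda$ for which all the preceding results hold, and let $f_0,a,b,r$ be as in Theorem~\ref{A}. Since $\Theta$ is nonempty, we have $k\ge5$.

\subsection{The second moment estimate}
Let $g$ be a function on $G$ with $\widehat g\in C_c^\infty(\Theta)$. Its autocorrelation
\[
\Phi(y)=\int_Gg(z+y)\overline{g(z)}\,dz=\int_{\widehat G}|\widehat g(\theta)|^2e(\theta y)\,d\theta
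\]
decays rapidly. For segments $\sigma=(x,n)$ and $\sigma'=(x',n')$, put
\[
K(\sigma,\sigma')=\EE\Big[\Phi(S_nf_\beta(x))\,\overline{\Phi(S_{n'}f_\beta(x'))}\Big].
\]

\begin{proposition}\label{prop:main}
For every $M$,
\begin{equation}\label{eq:main}
\sum_{n,n'\ge1}\ \int_{\Omega_M\cap T^{-n}\Omega_M}\int_{\Omega_M\cap T^{-n'}\Omega_M}|K(\sigma,\sigma')|\,dx'\,dx<\infty.
\end{equation}
\end{proposition}

\begin{proof}
The function $|K|$ is bounded and symmetric. It is therefore enough to show that the terms with $n'\le n$ and $q_{(m-1)L}<n\le q_{mL}$ have a sum which decays exponentially in $m$. Let $m\ge M$ be large and put $\ell=mL$. We distinguish three cases according to the pair of types at level $\ell$.

\emph{The pair is not in $\cE_m$.} In more than $6\varepsilon m$ of the first $m$ blocks, some end is linked to no other end. At most $\varepsilon m$ of these blocks are not bounded. In at most $4\varepsilon m$ of them, one of the four ends is irregular. So at least $\varepsilon m$ bounded blocks have an isolated end. Each term $\|\theta a_j\|^2$ is at most $1/4$. Proposition~\ref{prop:twist} therefore gives, for $\theta,\theta'\in\Theta$,
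\begin{equation}\label{eq:product}
\prod_{j=3}^k\sup_\eta|\Psi(\theta a_j,\theta'a_j,\eta)|\le\exp\big(-\varepsilon m(C_\pi-\tfrac12)/\Lambda\big)\le e^{-3\chi_1\ell}.
\end{equation}

By \eqref{eq:sum}, the quantity $e(\theta S_nf_\beta(x)-\theta'S_{n'}f_\beta(x'))$ is a constant of modulus one times a product of functions of the individual $\beta_j$. In the variables $a_j\beta_j$, its expectation is a fixed multiple of a convolution of $k$ bounded compactly supported functions, evaluated at $b$. This convolution is continuous and has an integrable Fourier transform. Fourier inversion gives
\[
\big|\EE\,e\big(\theta S_nf_\beta(x)-\theta'S_{n'}f_\beta(x')\big)\big|
\le C\int_\R\prod_{j=1}^k|\Psi(\theta a_j,\theta'a_j,a_j\eta)|\,d\eta.
\]
Apply Cauchy--Schwarz and Plancherel to the first two factors, and \eqref{eq:product} to the others. Integrating in $\theta$ and $\theta'$, we obtain $|K|\le Ce^{-3\chi_1\ell}$. There are at most $q_\ell^2$ pairs $(n,n')$, so this case contributes at most $e^{-\chi_1\ell+o(\ell)}$.

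\emph{The pair is in $\cE_m\setminus\cS_m$.} Now $\sigma$ satisfies \eqref{eq:large}. Proposition~\ref{prop:conc} and the decay of $\Phi$ give
\[
|K|\le\sup|\Phi|\cdot\EE|\Phi(S_nf_\beta(x))|\le Ce^{-c_1\ell}.
\]
A pair of types fixes $n$ and $n'$, and confines $(x,x')$ to a set of area at most $W_\ell^2$. By Lemma~\ref{lem:count}, the contribution is at most
\[
Ce^{-c_1\ell}W_\ell^2\,\#\cE_m\le e^{(\delta-c_1)\ell+o(\ell)}.
\]

\emph{The pair is in $\cS_m$.} By Lemmas~\ref{lem:count} and~\ref{lem:exclusion}, the contribution is at most
\[
CW_\ell^2\,\#\cS_m\le e^{(\delta-\chi_2/2)\ell+o(\ell)}.
\]
All three exponents are negative.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
We give the argument for the flow and then indicate the changes for the map.

\emph{Correlations.} Consider functions $v(x,s,z)=h(x)\psi(s)g(z)$, with $g$ as above. Here $|h|\le1$ and $h$ vanishes outside $\Omega_M$, while $\psi$ is bounded and vanishes outside $[0,r_0)$. Let $\kappa(t)=\int\psi(s+t)\overline{\psi(s)}\,ds$. Splitting according to the number of returns to the base, we find
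\begin{equation}\label{eq:corr}
\langle v\circ\phi_t,v\rangle=\|h\|_2^2\,\|g\|_2^2\,\kappa(t)+c(t)+\overline{c(-t)},
\end{equation}
where $c=\sum_{n\ge1}c_n$ and
\[
c_n(t)=\int_Ih(T^nx)\overline{h(x)}\,\kappa(t-S_nr(x))\,\Phi(S_nf_\beta(x))\,dx.
\]
For each $t$, only finitely many terms are nonzero. Integrate first in $t$ and in $\beta$. This shows that $|\EE\langle c_n,c_{n'}\rangle_{L^2(\R)}|$ is at most $\|\kappa\|_2^2$ times the $(n,n')$ term of \eqref{eq:main}. Consequently
\begin{equation}\label{eq:uniform}
\sum_nc_n\ \text{ converges in }L^2(\PP\otimes dt),\ \text{ uniformly in }h.
\end{equation}
In particular, for almost every $\beta$, the spectral measure of $v$ has a density in $L^2(\R)$.

\emph{Absolute continuity.} Since $\Leb(\Omega_M)\to1$, countably many such $v$ span a dense subspace of the functions in $H_\Theta$ supported in the box $I\times[0,r_0)\times G$. For almost every $\beta$, all of them have absolutely continuous spectral measures. Let $v'\in H_\Theta$ have a singular spectral measure. Every $v'\circ\phi_t$ is orthogonal to these functions, so it vanishes on the box. The images of the box at the times in $r_0\Z$ cover the phase space. Hence $v'=0$, and the spectrum on $H_\Theta$ is absolutely continuous.

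\emph{Lebesgue type.} Let $U\subset\Theta$ be a nonempty open interval. Choose $g$ with $\widehat g\in C_c^\infty(U)$ and $\|g\|_2=1$. Take $\psi=\one_{[0,r_0)}$ and $M$ with $\Leb(\Omega_M)>0$. For $j\ge1$, let
\[
h_j(x)=e(jx^2)\one_{\Omega_M}(x),
\]
and denote the corresponding functions by $v_j$, $c^{(j)}$ and $c^{(j)}_n$.

As $T$ has no periodic points, $(T^nx)^2-x^2$ is piecewise affine with nonzero slopes. By the Riemann--Lebesgue lemma, $c_n^{(j)}(t)\to0$ as $j\to\infty$, for fixed $n$, $t$ and $\beta$. These functions are dominated by $\sup|\Phi|\int_I|\kappa(t-S_nr(x))|\,dx$, which is square-integrable in $t$. Together with \eqref{eq:uniform}, this shows that $\EE\|c^{(j)}\|_2^2\to0$. By Fatou's lemma, almost surely
\[
\liminf_{j\to\infty}\|c^{(j)}\|_2=0.
\]
For such $\beta$, formula \eqref{eq:corr} shows that a subsequence of the spectral densities of the $v_j$ converges in $L^2(\R)$ to $\Leb(\Omega_M)|\widehat\psi|^2$. This limit is positive almost everywhere. So no set of positive Lebesgue measure is null for the spectral type on $H_U$. That type is therefore Lebesgue.

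\emph{Multiplicity.} Apply the last step to infinitely many disjoint intervals $U\subset\Theta$. The spaces $H_U$ are invariant and mutually orthogonal, and each has Lebesgue type. Thus the multiplicity on $H_\Theta$ is infinite almost everywhere.

For the map $T_{f_\beta}$, let $t$ range over $\Z$, take $r=1$, omit $\psi$, and replace $\kappa$ by $\one_{\{0\}}$. The argument is unchanged, and the limiting spectral density is the constant $\Leb(\Omega_M)$.\qed

\begin{remark}\label{rem:meas}
The conclusion follows from countably many conditions of the form $\|c\|_2<\infty$ or $\liminf_j\|c^{(j)}\|_2=0$. The test functions can be drawn from a countable family independent of $f_0,a,b$. These conditions are jointly measurable in $\beta$ and in any further parameters on which the cocycle depends measurably. This justifies the uses of Fubini's theorem below.
\end{remark}

\section{Step cocycles and $\Z$-covers}\label{sec:applications}

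We deduce the remaining theorems from Theorem~\ref{A}. In each case, conservativity follows from Atkinson's theorem \cite{At}: an integrable real cocycle of mean zero over an ergodic probability-preserving transformation is recurrent.

\begin{proof}[Proof of Theorem~\ref{B}]
A mean-zero step function with $k$ discontinuities has the form
\[
\sum_{j=1}^ka_j\one_{[0,\beta_j)}-a\cdot\beta,
\]
and the measure class is that of Lebesgue measure in $(a,\beta)$. For each $a$ and $b$, apply Theorem~\ref{A} with $G=\R$ and $f_0=-b$. The set $\Theta$ is nonempty because $k>12C_\pi$. Fubini's theorem gives the Lebesgue component for almost every $(a,\beta)$.

Ergodicity for almost every IET and almost every such function with $k\ge2$ is \cite[Theorem~1.1]{ABT}. Finally, a rigid transformation has singular spectrum, by the Riemann--Lebesgue lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
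By the construction of zippered rectangles \cite{Ve1}, the vertical flow on almost every $S$ is a special flow over an IET satisfying Theorem~\ref{A}, with a roof constant on the exchanged intervals. Only finitely many permutations are needed for a given stratum. Let $C$ be the largest of their constants $C_\pi$.

For almost every driftless configuration, the points $p_j$ lie inside the rectangles and have distinct abscissas $\beta_j$. The preimage of the base interval in the cover is $I\times\Z$, and the return map to it is a skew product $T_f$. Inside the exchanged intervals, $f$ is discontinuous exactly at the $\beta_j$, where its jump is the monodromy around $p_j$. With a suitable orientation, $f$ thus has the form \eqref{eq:f}, with $f_0$ constant on the exchanged intervals. The function $f_0$ does not change when the $p_j$ move in small discs. The driftless condition reads $a\cdot\beta=-\int f_0$. Countably many such charts suffice, and Theorem~\ref{A} applies in each.

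It remains to estimate the complement of $\Theta$. The maps $\theta\mapsto a_j\theta$ preserve the measure on $\R/\Z$. By H\"older's inequality,
\begin{align*}
\Leb(\Theta^c)&\le\int_0^1\exp\Big(1-\frac1C\sum_{j=1}^k\|\theta a_j\|^2\Big)\,d\theta\\
&\le\int_0^1\exp\Big(1-\frac{k\|\theta\|^2}{C}\Big)\,d\theta\le5\sqrt{C/k}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
On $(0,1)$ we have $f=-1+\sum_{j\ge1}a_j\one_{[0,\beta_j)}$, with $a_j=2(-1)^{j+1}$. The sum is finite at each point. Fix $k$ and condition on $(\beta_j)_{j>k}$. Then $f$ has the form \eqref{eq:f}, with
\[
f_0=-1+\sum_{j>k}a_j\one_{[0,\beta_j)},\qquad b=1-\sum_{j>k}a_j\beta_j.
\]
The conditional law of $(\beta_1,\dots,\beta_k)$ is absolutely continuous with respect to $\PP$. By Theorem~\ref{A}, almost surely and for all large $k$, the spectrum is countable Lebesgue on $H_{\Theta_k}$, where
\[
\Theta_k=\{\theta:\ k\|2\theta\|^2>C_\pi\}.
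\]
These sets increase to the complement of $\{0,1/2\}$, so the union of the spaces $H_{\Theta_k}$ is dense in $L^2(I\times\Z)$. The whole spectrum is therefore absolutely continuous and contains a countable Lebesgue component. Hence it is countable Lebesgue.
\end{proof}

\appendix
\section{The example of rotations}\label{app}

The hypothesis on the genus cannot be dropped. This follows from a classical argument with weak limits of Koopman operators, of the kind also used in \cite{Be}.

\begin{proposition}
Let $T$ be an irrational rotation, and let $f\colon I\to G$ have bounded variation and mean zero. Then $T_f$ has singular spectrum.
\end{proposition}

\begin{proof}
Let $Q_n$ be the denominators of the rotation number. By the Denjoy--Koksma inequality, the sums $S_{Q_n}f$ are uniformly bounded. Along a subsequence, the laws of $(x,S_{Q_n}f(x))$ converge to a measure $d\nu_x(y)\,dx$, where the $\nu_x$ are compactly supported probability measures.

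Since $T^{Q_n}$ tends to the identity, the Koopman operators of $T_f^{Q_n}$ converge weakly along this subsequence to
\[
Jv(x,z)=\int v(x,z+y)\,d\nu_x(y).
\]
The Fourier transform of $\nu_x$ is entire and not identically zero, so $J$ is injective. By the Riemann--Lebesgue lemma, every vector with absolutely continuous spectral measure lies in $\ker J$. Such a vector is therefore zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABT} F. Argentieri, P. Berk and F. Trujillo, \emph{Ergodicity of skew products over typical IETs}, arXiv:2405.07645.

\bibitem{ACRT} M. Artigiani, R. Castorrini, D. Ravotti and Y. Tumarkin, \emph{Maharam-Pollicott-Ruelle resonances and self-similar translation flows on Abelian covers}, arXiv:2607.11482.

\bibitem{At} G. Atkinson, \emph{Recurrence of co-cycles and random walks}, J. London Math. Soc. (2) \textbf{13} (1976).

\bibitem{AF} A. Avila and G. Forni, \emph{Weak mixing for interval exchange transformations and translation flows}, Ann. of Math. \textbf{165} (2007).

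\bibitem{AGY} A. Avila, S. Gou\"ezel and J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES \textbf{104} (2006).

\bibitem{Be} P. Berk, \emph{On disjointness of 3-IETs from mixing and lightly mixing systems}, arXiv:2610.16657.

\bibitem{BL} P. Berk and E. Lanneau, \emph{Ergodicity for infinite abelian covers of half-translation surfaces}, arXiv:2612.22452.

\bibitem{BS} A. Bufetov and B. Solomyak, \emph{H\"older regularity for the spectrum of translation flows}, J. \'Ec. polytech. Math. \textbf{8} (2021).

\bibitem{CR} J. Chaika and D. Robertson, \emph{Ergodicity of skew products over linearly recurrent IETs}, J. London Math. Soc. (2) \textbf{100} (2019).

\bibitem{CF} J.-P. Conze and K. Fr\k{a}czek, \emph{Cocycles over interval exchange transformations and multivalued Hamiltonian flows}, Adv. Math. \textbf{226} (2011).

\bibitem{FFK} B. Fayad, G. Forni and A. Kanigowski, \emph{Lebesgue spectrum of countable multiplicity for conservative flows on the torus}, J. Amer. Math. Soc. \textbf{34} (2021).

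\bibitem{Fo1} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. \textbf{155} (2002).

\bibitem{Fo2} G. Forni, \emph{Twisted translation flows and effective weak mixing}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem{FU} K. Fr\k{a}czek and C. Ulcigrai, \emph{Non-ergodic $\Z$-periodic billiards and infinite translation surfaces}, Invent. Math. \textbf{197} (2014).

\bibitem{HP} H. Helson and W. Parry, \emph{Cocycles and spectra}, Ark. Mat. \textbf{16} (1978).

\bibitem{ILR} A. Iwanik, M. Lema\'nczyk and D. Rudolph, \emph{Absolutely continuous cocycles over irrational rotations}, Israel J. Math. \textbf{83} (1993).

\bibitem{Ka} A. Katok, \emph{Interval exchange transformations and some special flows are not mixing}, Israel J. Math. \textbf{35} (1980).

\bibitem{Ma} H. Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. \textbf{115} (1982).

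\bibitem{Ve1} W. Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. \textbf{115} (1982).

\bibitem{Ve2} W. Veech, \emph{The metric theory of interval exchange transformations I. Generic spectral properties}, Amer. J. Math. \textbf{106} (1984).

\bibitem{Zo} A. Zorich, \emph{Finite Gauss measure on the space of interval exchange transformations. Lyapunov exponents}, Ann. Inst. Fourier \textbf{46} (1996).

\end{thebibliography}

\end{document}
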